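# Uniqueness and rigidity for conformally compact Einstein manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, in every dimension $n\ge3$, a closed conformal manifold whose Yamabe constant is close to that of the round sphere bounds at most one conformally compact Einstein manifold. Neither the topology nor the curvature of the boundary is otherwise restricted. We also prove that a complete Einstein manifold is the hyperbolic space as soon as a part of its conformal boundary is the round sphere minus a small closed set. Both proofs rest on the boundary values of distance functions.

## 0. Introduction

We ask how far a conformally compact Einstein manifold is determined by its conformal infinity. This is the uniqueness half of the boundary value problem behind the work of Fefferman and Graham [FG] and the AdS/CFT correspondence. Uniqueness fails in general, even for positive Yamabe type: a product $S^1\times S^{n-1}$ with a short circle bounds both a hyperbolic metric and AdS-Schwarzschild metrics [HP].

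For the round sphere the answer is known. Andersson and Dahl [AD] showed that a spin filling is the hyperbolic space, and Qing [Q] removed the spin condition for $3\le n\le6$. All dimensions were settled by Dutta and Javaheri [DJ] and Li, Qing and Shi [LQS]. The latter also proved that a filling has curvature close to $-1$ when the Yamabe constant of its boundary is almost maximal.

Apart from results for homogeneous boundaries, such as [Li], the uniqueness theorems known to us beyond the round sphere concern small neighborhoods of model metrics. Chang, Ge, Jin and Qing [CGJQ] treat a $C^6$ neighborhood of the round metric. Chang, Yang and Zhang [CYZ] treat neighborhoods of the products $S^1\times S^{n-1}$ with a long circle. In another direction, Lee and Wang [LW] and Chang and Ge [CG1], [CG2] proved rigidity for the flat boundary $\mathbb R^n$ under decay conditions. For $n=3$ these conditions were recently removed by Loren [Lo] and by Mazurowski, Wang, Yao and Zhou [MWYZ].

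Throughout, $n\ge3$ and $(X^{n+1},g)$ is connected and complete with $\operatorname{Ric}=-ng$. Let $(\Omega^n,[h])$ be a smooth conformal manifold. We call it a *conformal boundary* of $X$ if $X\cup\Omega$ is a manifold with boundary $\Omega$ and, for a defining function $\rho$, the metric $\rho^2g$ has a $C^{3,\alpha}$ extension inducing $[h]$. If $X\cup\Omega$ is compact, $X$ is conformally compact, and we call it a *filling* of $(\Omega,[h])$. For fillings a $C^2$ extension suffices, by [CDLS]. We write $Y$ for the Yamabe constant.

**Theorem 0.1.** *For every $n\ge3$ there is $\epsilon=\epsilon(n)>0$ with the following property. Let $(M^n,[h])$ be a closed connected conformal manifold with*
$$Y(M,[h])>(1-\epsilon)\,Y(S^n).$$
*Then any two fillings of $(M,[h])$ are isometric, by an isometry that extends continuously to the identity of $M$.*

This contains the rigidity of the round sphere and the uniqueness statements just quoted from [CGJQ] and [CYZ]. It requires no closeness to a model and no bound on the boundary metric. It also shows that every conformal transformation of $M$ extends to an isometry of the filling.

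**Corollary 0.2.** *If in Theorem 0.1 the class $[h]$ is locally conformally flat, then it has exactly one filling, and that filling has constant curvature $-1$.*

Such classes exist, for instance, on the connected sum of any number of copies of $S^1\times S^{n-1}$ [Kb].

Our second theorem keeps the round boundary but allows a singular set, near which nothing is assumed. Put
$$d_n=\frac{n(n-2)}{n+2}=n-4+\frac8{n+2}.$$

**Theorem 0.3.** *Let $\Lambda\subset S^n$ be a closed set of finite $d_n$-dimensional Hausdorff measure. If the round $S^n\setminus\Lambda$ is a conformal boundary of $(X,g)$, then $(X,g)$ is the hyperbolic space.*

When $\Lambda$ is a point, this is the rigidity for the boundary $\mathbb R^n$, in all dimensions and without decay conditions.

**Corollary 0.4.** *Let $X$ be conformally compact and let $M$ be a component of its boundary. Suppose that the universal cover of $M$ is conformal to $S^n\setminus\Lambda$, with $\Lambda$ as in Theorem 0.3, and that $\pi_1(M)\to\pi_1(X)$ is injective. Then $g$ has constant curvature $-1$. The condition on the universal cover holds for*

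*(a) every closed locally conformally flat $M$ with $Y(M)\ge0$;*

*(b) the products $S^j\times\Sigma^{n-j}$ with $j\ge3$ and $\Sigma$ closed hyperbolic, which have negative Yamabe type when $j<n/2$.*

In particular, for every length of the circle, a filling of $S^1\times S^{n-1}$ on $S^1\times D^n$ is hyperbolic. In [CYZ] rigidity for all lengths is proved for fillings of nonpositive curvature. The AdS-Schwarzschild metrics show that the condition on $\pi_1$ is needed.

The starting point is the construction of [DJ] and [LQS], which attaches to each $p\in X$ a test function $\phi_p$ for the Yamabe functional of the boundary. Our main step is a converse. When $Y$ is almost maximal, an almost minimizer that overlaps one of the $\phi_p$ is close to another of them (Proposition 3.3). So the boundary recognizes the points of its filling, and this yields an almost isometry between two fillings. Representing points by densities on the boundary is an idea familiar from [BCG].

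Section 1 fixes notation and records some formulas on the hyperbolic space. Section 2 constructs the functions $\phi_p$ and proves Theorem 0.3. Section 3 studies almost minimizers. Section 4 compares two fillings and proves Theorem 0.1.

## 1. On the hyperbolic space and its boundary

Set
$$q=\frac{2n}{n-2},\qquad N=q-1,\qquad q'=\frac qN,\qquad c=\frac4{n(n-2)}.$$
For a metric $h$ on an $n$-manifold let $dv=dv_h/|S^n|$, and use this measure in all norms. Put
$$L=-c\Delta_h+\frac{R_h}{n(n-1)},\qquad E(u,w)=\int\Big(c\langle\nabla u,\nabla w\rangle+\frac{R_h\,uw}{n(n-1)}\Big)dv,$$
and $E(u)=E(u,u)$. On a closed connected $M$, the number $\lambda=Y(M,[h])/Y(S^n)$ is the best constant in
$$\lambda\|u\|_q^2\le E(u).\tag{1.1}$$
If $\lambda>0$, then $L^{-1}$ exists and preserves positivity, and (1.1) gives
$$E(L^{-1}f)\le\lambda^{-1}\|f\|_{q'}^2,\qquad\|L^{-1}f\|_q\le\lambda^{-1}\|f\|_{q'}.\tag{1.2}$$

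Let $H$ be the hyperbolic $(n+1)$-space with origin $o$, and let $\sigma$ be the uniform probability measure on the unit sphere $S^n\subset T_oH$. For $y=\exp_o(s\theta_y)$ we have, uniformly in $\theta\in S^n$,
$$\lim_{t\to\infty}\big(d(y,\exp_ot\theta)-t\big)=\log\big(\cosh s-\sinh s\,\langle\theta_y,\theta\rangle\big).\tag{1.3}$$
Define
$$P_y(\theta)=\big(\cosh s-\sinh s\,\langle\theta_y,\theta\rangle\big)^{-\frac{n-2}2}.$$
Then $LP_y=P_y^N$ and $\|P_y\|_q=1$. The $P_y$ are exactly the nonnegative functions of norm one giving equality in (1.1) on $S^n$ [Au].

As $s\to\infty$, the kernels $P_y^q$ and $P_y^N/\int P_y^N d\sigma$ are approximate identities at $\theta_y$. Since $q>2$,
$$\eta(s):=\int P_y^2\,d\sigma\longrightarrow0.\tag{1.4}$$

As a function of $y$, $P_y(\theta)$ satisfies $\Delta P=-\frac{n^2-4}4P$. So $I(s)=\int P_y\,d\sigma$ is radial and strictly superharmonic, with $I(0)=1$. Hence
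$$D(s)=\big(2-2I(s)\big)^{1/2}\tag{1.5}$$
is continuous and strictly increasing, with $D(0)=0$.

## 2. Conformal boundaries and the distance functions

Let $(\Omega,[h])$ be a conformal boundary of $X$, with $h$ smooth. The geodesic defining function $x$ of $h$ gives collar coordinates $(x,\xi)$ over a neighborhood of any compact $K\subset\Omega$. In them $g=x^{-2}(dx^2+h_x)$ with $h_0=h$, and $r=-\log x$ satisfies
$$\nabla^2r=g-dr^2+O(x^2),\qquad\Delta r=n+\frac{R_h}{2(n-1)}x^2+o(x^2);\tag{2.1}$$
see [L, Section 5] or [FG].

Take $x_0$ small, depending on $K$. Along a unit speed curve in the collar, $|\dot r|\le1$ and $|\dot\xi|_h\le2x$. So if $\xi\in K$ and $x<s\le x_0$, a curve of length at most $\log(s/x)$ starting at $(x,\xi)$ stays in
$$\{(x',\xi'):\ x'\le s,\ d_h(\xi,\xi')\le2s\}.\tag{2.2}$$

The next three lemmas follow ideas of [DJ] and [LQS]. For $n=3$, local versions with a distributional inequality appear in [Lo] and [MWYZ]. We give proofs in the form needed here. Write $d_p=d(p,\cdot)$.

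**Lemma 2.1.** *The function $d_p-r$ extends continuously to $\Omega$. Its boundary value $b_p$ is locally Lipschitz, locally uniformly in $p$, and*
$$|b_p-b_{\tilde p}|\le d(p,\tilde p),\qquad b_p(\xi)\le(d_p-r)(x,\xi).\tag{2.3}$$
*If $\xi\in K$ and $s=e^{b_p(\xi)}<x_0$, then $p$ lies in the set (2.2).*

*Proof.* For the first assertion we may shrink $x_0$ so that $p$ is outside the collar. Let $z=(x,\xi)$ with $\xi\in K$ and $x$ small, and put $\ell=\log(x_0/x)$. Let $\gamma:[0,T]\to X$ be a minimizing geodesic from $p$ to $z$.

We have $\ell\le T\le\ell+C$, and $\gamma([T-\ell,T])$ lies in the collar by (2.2). The point $\gamma(T-\ell)$ lies in the compact ball $\overline B(p,C)$, so $r$ is bounded there. Thus $a=(r\circ\gamma)'$ satisfies $\int_{T-\ell}^T(1-a)\,dt\le C$. Hence $a(t_0)\ge\frac12$ for some $t_0$ with $0\le t_0-(T-\ell)\le C$.

Since $\nabla r$ is in the kernel of $\nabla^2r$, (2.1) gives $a'\ge(1-Cx^2)(1-a^2)\ge0$. So $x$ decays exponentially after time $t_0$, and integration gives
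$$1-a(T)\le Ce^{-2(T-t_0)}\le Cx(z)^2.$$
Wherever $d_p$ is differentiable, then, $|\nabla(d_p-r)|_g^2=2(1-a(T))\le Cx^2$. Therefore $d_p-r$ is Lipschitz for $x^2g$, with a constant locally uniform in $p$.

Both inequalities in (2.3) follow from the triangle inequality. For the last assertion, let $s<s'\le x_0$. Then $d_p(x,\xi)<\log(s'/x)$ for small $x$. Apply (2.2) and let $s'\to s$. ∎

Define
$$\phi_p=\big(2e^{-b_p}\big)^{\frac{n-2}2},\qquad d\mu_p=\phi_p^q\,dv.$$
Replacing $h$ by $e^{2w}h$ replaces $b_p$ by $b_p+w$. So the metric $\phi_p^{4/(n-2)}h$ does not depend on the representative.

Let $S_p$ be the unit sphere in $T_pX$, with uniform probability measure $\sigma$, and put
$$\mathcal R_p=\{(\xi,\theta)\in\Omega\times S_p:\ b_{\exp_p(t\theta)}(\xi)=b_p(\xi)-t\ \text{ for all }t\ge0\}.$$
Suppose that $z_j\to\xi$ and that the initial directions of minimizing geodesics from $p$ to $z_j$ converge to $\theta$. Then $(\xi,\theta)\in\mathcal R_p$ by Lemma 2.1. In particular, every $\xi$ occurs in $\mathcal R_p$. By (2.3) the corresponding geodesics are rays.

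**Lemma 2.2.** *We have $L\phi_p\le\phi_p^N$ weakly on $\Omega$.*

*Proof.* For a linear elliptic operator with smooth coefficients and a continuous right side, a continuous viscosity subsolution is a distributional subsolution [I]. So let a smooth $\psi$ touch $\phi_p$ from above at $\xi$. We must show that $L\psi\le\psi^N$ at $\xi$.

By conformal covariance we may assume $\psi=1$. Then $b_p\ge\log2$ near $\xi$, with equality at $\xi$, and we must show $R_h(\xi)\le n(n-1)$.

By (2.3), $d_p-r\ge\log2$ near $\xi$. Take $(\xi,\theta)\in\mathcal R_p$ and let $\gamma(t)=\exp_p(t\theta)$. Lemma 2.1, applied to the point $\gamma(t)$, shows that $\gamma(t)\to\xi$ and $x(\gamma(t))\le2e^{-t}$ for large $t$. So $d_p-r\le\log2$ at $\gamma(t)$.

Consequently $d_p-r$ has a local minimum at $\gamma(t)$, and $x=2e^{-t}$ there. Since $\gamma$ is a ray, $d_p$ is smooth near $\gamma(t)$. The Laplacian comparison theorem gives
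$$\Delta r\le\Delta d_p\le n\coth t=n+\frac n2x^2+O(x^4).$$
Compare with (2.1) and let $t\to\infty$. ∎

**Lemma 2.3.** *For every $t>0$,*
$$\mu_p(\Omega)\le\frac{\operatorname{vol}B(p,t)}{\operatorname{vol}B_H(o,t)}\le1.$$
*If $X$ is a filling of $\Omega$, there is a measure $\pi_p$ concentrated on $\mathcal R_p$ whose first marginal is $\mu_p$ and whose second marginal is at most $\sigma$.*

*Proof.* Let $m_t$ be the restriction of $n2^ne^{-nt}|S^n|^{-1}dv_g$ to $B(p,t)$. Over $K$ and near the boundary, this ball is described by $x>e^{b_p-t+o(1)}$. Also $dv_g=(1+o(1))x^{-n-1}dx\,dv_h$. Integrating in $x$, we see that the part of $m_t$ over $K$ converges weakly to $\mu_p|_K$. The Bishop–Gromov theorem now gives the first assertion.

Off the cut locus let $\theta(z)\in S_p$ be the direction of the minimizing geodesic to $z$. Bishop's inequality for the volume element gives $\theta_*m_t\le\sigma$. For a filling, let $\pi_p$ be a weak subsequential limit of the images of $m_t$ under $z\mapsto(z,\theta(z))$. It is concentrated on $\mathcal R_p$ by the observation preceding Lemma 2.2. ∎

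**Theorem 2.4.** *Let $(M,[h])$ be closed and connected with $\lambda>0$. Let $\Lambda\subset M$ be closed, of finite $d_n$-dimensional Hausdorff measure. If $M\setminus\Lambda$ is a conformal boundary of $X$, then for all $p\in X$ and $t>0$,*
$$\lambda^{n/2}\le\|\phi_p\|_q^q\le\frac{\operatorname{vol}B(p,t)}{\operatorname{vol}B_H(o,t)}\le1.$$

For $\Lambda=\emptyset$ this is the volume inequality of [LQS].

*Proof.* We have $d_n=n-2q'$ and $q'>1$. A compact set of finite $(n-2q')$-dimensional measure has zero $W^{2,q'}$ capacity. So there are smooth $\chi_j$ with $0\le\chi_j\le1$ and $\chi_j=1$ near $\Lambda$, tending to zero in $W^{2,q'}(M)$ [AH, Sections 3.3 and 5.1].

Let $f\ge0$ be smooth and let $w=L^{-1}f\ge0$. Lemma 2.2 gives
$$\int\phi_p\,L\big((1-\chi_j)w\big)\,dv\le\int\phi_p^Nw\,dv.$$
By Lemma 2.3, $\phi_p\in L^q(M)$, so we may let $j\to\infty$. With (1.2) this gives
$$\int\phi_pf\,dv\le\lambda^{-1}\|\phi_p\|_q^N\|f\|_{q'}.$$
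By duality, $\lambda\|\phi_p\|_q\le\|\phi_p\|_q^N$. Since $\phi_p>0$ and $q/(q-2)=n/2$, the first inequality follows. The others are Lemma 2.3. ∎

*Proof of Theorem 0.3.* Here $\lambda=1$, so equality holds in the Bishop–Gromov theorem for all radii. Hence $X=H$. ∎

*Proof of Corollary 0.4.* Since $\pi_1(M)$ injects, the universal cover of $M$ is a conformal boundary of the universal cover of $X$. Apply Theorem 0.3 to the latter.

For (a) we use the theorem of Schoen and Yau [SY], completed in low dimensions in [LUY] and [CL]. It states that the universal cover of a closed locally conformally flat manifold of nonnegative scalar curvature is conformal to $S^n\setminus\Lambda$, with $\dim\Lambda\le\frac{n-2}2$. This number is less than $d_n$.

For (b), $S^j\times H^{n-j}$ is conformal to $S^n\setminus S^{n-j-1}$, and $n-j-1\le n-4<d_n$. ∎

## 3. Almost minimizers of the Yamabe functional

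In this section $(M_k,[h_k])$ is a sequence of closed connected conformal manifolds with $\lambda_k\to1$, the $X_k$ are fillings, and $p_k\in X_k$ are arbitrary points. We suppress $k$, and $o(1)$ refers to $k\to\infty$. Because the points are arbitrary, the resulting estimates are uniform in $p$.

Call a sequence of Lipschitz functions $u\ge0$ *almost minimizing* if $\|u\|_q\to1$ and $E(u)\to1$. By Lemma 2.2 and (1.1),
$$\lambda\|\phi_p\|_q^2\le E(\phi_p)\le\|\phi_p\|_q^q.$$
So Theorem 2.4 shows that $\phi_p$ is almost minimizing.

By the pinching theorem of [LQS], the sectional curvatures of $X$ tend uniformly to $-1$. Theorem 2.4 excludes collapsing. By the compactness theory for Einstein metrics, $(X,p)$ subconverges smoothly to a hyperbolic manifold whose balls have the volume of those of $H$, that is, to $H$. So the injectivity radius of $X$ tends to infinity, and each covariant derivative of the curvature is uniformly bounded.

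Identify $T_pX$ isometrically with $T_oH$, and let $e=\exp_p\circ\exp_o^{-1}:H\to X$. On compact sets, $e^*g\to g_H$ smoothly and $d(e(y),e(z))\to d(y,z)$ uniformly. Write
$$\phi=\phi_p,\qquad\mu=\mu_p,\qquad\pi=\pi_p,\qquad\phi_y=\phi_{e(y)},\qquad f_y=\phi_y/\phi.$$
By (2.3), $|\log f_y|\le\frac{n-2}2d(o,y)$. The second marginal of $\pi$ is at most $\sigma$ and has mass tending to one, so it tends to $\sigma$ in total variation.

**Lemma 3.1.** *For each $m<\infty$ we have $\int|f_y(\xi)-P_y(\theta)|^m\,d\pi\to0$, locally uniformly in $y$.*

*Proof.* For $(\xi,\theta)\in\mathcal R_p$ and $t>0$, (2.3) gives
$$b_{e(y)}(\xi)-b_p(\xi)\le d\big(e(y),\exp_pt\theta\big)-t.$$
Let $k\to\infty$ and then $t\to\infty$. By (1.3), $f_y(\xi)\ge P_y(\theta)-o(1)$ uniformly on $\mathcal R_p$.

On the other hand, $\int f_y^q\,d\pi=\|\phi_y\|_q^q\le1$ and $\int P_y^q\,d\pi\to1$. So $f_y^q-P_y^q\to0$ in $L^1(\pi)$. Both functions are bounded above and away from zero, and the lemma follows. ∎

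**Lemma 3.2.** *If $u$ and $\tilde u$ are almost minimizing, then*
$$E(u-\tilde u)=2-2\int u^N\tilde u\,dv+o(1).$$

*Proof.* Let $w=L^{-1}(u^N)$. By (1.2),
$$E(u-w)=E(u)-2\|u\|_q^q+E(w)\le E(u)-2\|u\|_q^q+\lambda^{-1}\|u\|_q^{2N}=o(1).$$
Hence $E(u,\tilde u)=E(w,\tilde u)+o(1)=\int u^N\tilde u\,dv+o(1)$. ∎

Since $\int\phi^N\phi_y\,dv=\int f_y\,d\mu\to I(d(o,y))$, the two lemmas give, for each fixed $R$,
$$E(\phi_p-\phi_{\tilde p})^{1/2}=D\big(d(p,\tilde p)\big)+o(1)\qquad\text{whenever }d(p,\tilde p)\le R.\tag{3.1}$$

The next proposition is the main step. The manifolds $M_k$ are not known to converge in any smooth sense, so we pass to the limit only in the distributions of functions.

**Proposition 3.3.** *Let $u$ be almost minimizing, with $\liminf\int\phi^Nu\,dv>0$. Then there is $y\in H$ such that $E(u-\phi_y)\to0$ along a subsequence.*

*Proof.* Let $f=u/\phi$, so that $\int f^q\,d\mu\to1$. Along a subsequence, the image of $\pi$ under $(\xi,\theta)\mapsto(\theta,f(\xi))$ converges weakly to a probability measure $d\nu_\theta(\tau)\,d\sigma(\theta)$ on $S^n\times[0,\infty)$. Integrals of continuous functions that are $O(1+\tau^m)$ with $m<q$ also converge. We first show that almost every $\nu_\theta$ is a point mass.

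*Step 1: an energy bound.* For Lipschitz functions $\psi,a,b$,
$$E(\psi a,\psi b)=c\int\psi^2\langle\nabla a,\nabla b\rangle\,dv+E(\psi,\psi ab).\tag{3.2}$$
Put $\mathcal E(a,b)=c\int\phi^2\langle\nabla a,\nabla b\rangle\,dv$ and $\mathcal E(a)=\mathcal E(a,a)$. If $0\le a\le A$, test Lemma 2.2 with $\phi(A-a)$. This gives
$$-E(\phi,\phi a)\le A\big(\|\phi\|_q^q-E(\phi)\big)=A\,o(1).\tag{3.3}$$

Fix $T>0$ and let $v=\min(f,T)$. The energies of $\min(u,T\phi)=\phi v$ and $\max(u,T\phi)$ are nonnegative, and their sum is $E(u)+T^2E(\phi)$. So (3.2) and (3.3) give
$$\mathcal E(v)\le1+T^2+o(1).\tag{3.4}$$

*Step 2: a cutoff of small energy.* Fix $s>0$ and write $\eta=\eta(s)$. Let $\operatorname{avg}$ denote the average over $y\in\partial B_H(o,s)$. The function $w=\operatorname{avg}f_y^2$ is Lipschitz, and it is bounded independently of $k$. Since $P_y(\theta)$ is symmetric in $\theta$ and $\theta_y$, Lemma 3.1 gives $\int|w-\eta|\,d\mu\to0$. Thus $z=(w-2\eta)_+$ satisfies $\int z\,d\mu\to0$.

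By (3.2), Lemma 2.2 for $\phi_y$, and (3.3),
$$\tfrac12\mathcal E(f_y^2,z)\le\mathcal E(f_y,f_yz)=E(\phi_y,\phi_yz)-E(\phi,\phi f_y^2z)\le\int f_y^qz\,d\mu+o(1)=o(1),$$
uniformly in $y$. Averaging gives $\mathcal E(z)=\mathcal E(w,z)\to0$.

Put $\zeta=(1-z/\eta)_+$. Then $\int(1-\zeta)\,d\mu\to0$ and $\mathcal E(\zeta)\to0$, and $\zeta=0$ where $w\ge3\eta$. With (3.4),
$$c\int\phi^2w\,|\nabla(\zeta v)|^2dv\le3\eta\,\mathcal E(\zeta v)\le3\eta(1+T^2)+o(1).\tag{3.5}$$

*Step 3: each $\nu_\theta$ is a point mass.* Apply (1.1) to $\phi_y\zeta v$. By (3.2) and Lemma 2.2,
$$\lambda\Big(\int f_y^q(\zeta v)^q\,d\mu\Big)^{2/q}\le\int f_y^qv^2\,d\mu+c\int\phi^2f_y^2\,|\nabla(\zeta v)|^2dv.$$
Let $A_m(\theta)=\int\min(\tau,T)^m\,d\nu_\theta(\tau)$. Average over $y$, use (3.5), and let $k\to\infty$. By Lemma 3.1,
$$\operatorname{avg}\left[\Big(\int P_y^qA_q\,d\sigma\Big)^{2/q}-\int P_y^qA_2\,d\sigma\right]\le3\eta(s)(1+T^2).$$

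Now let $s\to\infty$. The $A_m$ are bounded and $P_y^q$ is an approximate identity, so (1.4) gives
$$\int\big(A_q^{2/q}-A_2\big)\,d\sigma\le0.$$
Equality therefore holds in Jensen's inequality $A_2\le A_q^{2/q}$ for almost every $\theta$. This means that $\min(\tau,T)$ is constant $\nu_\theta$-almost everywhere. Letting $T$ run through the integers, we find that $\nu_\theta$ is the point mass at some $F(\theta)\ge0$.

By Fatou's lemma $\|F\|_q\le1$. Also $\int F\,d\sigma=\lim\int\phi^Nu\,dv>0$.

*Step 4: identification of $F$.* The left side in Lemma 3.2 is symmetric in the two functions. So for every $y\in H$,
$$\int\phi_y^Nu\,dv-\int\phi_yu^N\,dv\to0,\qquad\text{that is,}\qquad\int f_y^Nf\,d\mu-\int f_yf^N\,d\mu\to0.$$
By Lemma 3.1 and Hölder's inequality, we may pass to the limit. On the round sphere this gives
$$\int P_y^NF\,d\sigma=\int P_yF^N\,d\sigma=\int P_y^N\,L^{-1}(F^N)\,d\sigma.$$
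The normalized $P_y^N$ form an approximate identity, so $F=L^{-1}(F^N)$.

Hence $F\in H^1(S^n)$ and $\|F\|_q^2\le E(F)=\|F\|_q^q$. Since $0<\|F\|_q\le1$, we conclude that $\|F\|_q=1$ and that equality holds in (1.1). So $F=P_y$ for some $y$. For this $y$,
$$\int\phi_y^Nu\,dv\to\int P_y^q\,d\sigma=1,$$
and Lemma 3.2 finishes the proof. ∎

## 4. Comparison of two fillings

We keep the sequence $M=M_k$ with $\lambda_k\to1$, and now take two fillings $(X,g)$ and $(X',g')$ of each $M$. Primes refer to $X'$.

The collar coordinates of $h$ give a diffeomorphism $\iota$ between neighborhoods of infinity in $X$ and $X'$. By [CDLS] both metrics have polyhomogeneous expansions. By [FG] the terms preceding $x^n$, including the term $x^n\log x$, depend only on $h$. Thus
$$|\nabla^j(\iota^*g'-g)|_g=O(x^n)\qquad\text{for all }j.\tag{4.1}$$
The constants here depend on $k$, and we need no control of them. Likewise, "near infinity" means outside a compact set that may depend on $k$. Put
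$$\delta(p,p')=E(\phi_p-\phi'_{p'})^{1/2}.$$

**Lemma 4.1.** *For $p$ near infinity, $\delta(p,\iota(p))=o(1)$. Moreover, there is $C_0=C_0(n)\ge1$ such that, for $p$ near infinity, $\|\phi_p-\phi'_{p'}\|_q\le\frac12$ implies $d'(\iota(p),p')\le C_0$.*

*Proof.* Fix $k$ and let $p=(x,\xi)$. As $x\to0$, in coordinates dilated by $1/x$ about $\xi$, the metric converges on compact sets to the upper half-space metric. Use (2.3) at height $\tau x$, and let $x\to0$ and then $\tau\to0$. For each fixed $R$ we obtain, on $B_h(\xi,Rx)$,
$$\phi_p,\ \phi'_{\iota(p)}\ \ge\ (1-\kappa(x))\Big(\frac{2x}{x^2+d_h(\xi,\cdot)^2}\Big)^{\frac{n-2}2},\tag{4.2}$$
where $\kappa(x)\to0$ uniformly in $\xi$. The $L^q$ norm of the right side on this ball tends to one as $x\to0$ and then $R\to\infty$. So $\int\phi_p^N\phi'_{\iota(p)}\,dv\ge1-1/k$ near infinity, and Lemma 3.2 gives the first assertion.

For the second, fix $R=R(n)$ so that the $L^q$ norm of $\phi_p$ on $B_h(\xi,Rx)$ is at least $\frac34$ for small $x$. That of $\phi'_{p'}$ is then at least $\frac14$. So $b'_{p'}\le\log(Cx)$ at some point of the ball, with $C=C(n)$.

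By Lemma 2.1, $p'=(x',\xi')$ with $x'\le Cx$ and $d_h(\xi,\xi')\le(2C+R)x$. In particular, $p'$ is near infinity too. Exchanging the two fillings gives $x\le Cx'$. These inequalities bound $d'(\iota(p),p')$. ∎

**Lemma 4.2.** *For large $k$ there is a map $\Phi:X\to X'$, not necessarily continuous, which equals $\iota$ near infinity and satisfies, for each fixed $R$,*
$$d'\big(\Phi(p),\Phi(\tilde p)\big)=d(p,\tilde p)+o(1)\qquad\text{whenever }d(p,\tilde p)\le R.$$

*Proof.* Let $\delta_0=\frac17\min\big(D(\frac12),1\big)$ and
$$Z(p)=\{p'\in X':\ \delta(p,p')\le3\delta_0\}.$$
There are numbers $\epsilon_k\to0$ such that the following hold for large $k$ and all $p$.

1. If $p'\in Z(p)$, there is $p''$ with $d'(p',p'')<1$ and $\delta(p,p'')\le\epsilon_k$.
2. If $p',p''\in Z(p)$ and $d'(p',p'')\le2C_0$, then $d'(p',p'')<1$.

To prove (1), take any sequence of pairs $p,p'$ with $p'\in Z(p)$. By Lemma 3.2, Proposition 3.3 applies to $u=\phi_p$ in the pointed filling $(X',p')$. It gives, along a subsequence, points $p''$ at bounded distance from $p'$ with $\delta(p,p'')\to0$. By (3.1), $D(d'(p',p''))\le3\delta_0+o(1)$, so $d'(p',p'')<1$. Since the sequence was arbitrary, (1) follows. For (2), (3.1) gives $D(d'(p',p''))\le6\delta_0+o(1)<D(\frac12)$.

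By (2), the relation $d'<1$ is an equivalence relation on $Z(p)$. By (1), each class has a representative with $\delta(p,\cdot)\le\epsilon_k$.

Fix $s_0>0$ with $D(s_0)<\delta_0$, and suppose $d(p,\tilde p)\le s_0$. By (3.1), these representatives belong to $Z(\tilde p)$. Their mutual distances are at least one, so they lie in different classes there. By symmetry, $Z(p)$ and $Z(\tilde p)$ have the same number of classes.

As $X$ is connected, this number is constant. Near infinity it is one, by Lemma 4.1, (1.1) and (2). Therefore every $Z(p)$ is nonempty and has diameter at most one.

Choose $\Phi(p)$ with $\delta(p,\Phi(p))=o(1)$, taking $\Phi=\iota$ near infinity. If $d(p,\tilde p)\le s_0$, then $\Phi(p)$ and $\Phi(\tilde p)$ both lie in $Z(p)$. Hence $d(p,\tilde p)\le R$ implies $d'(\Phi(p),\Phi(\tilde p))\le R/s_0+1$. We may thus apply (3.1) in both fillings, and obtain
$$D\big(d'(\Phi(p),\Phi(\tilde p))\big)=D\big(d(p,\tilde p)\big)+o(1).$$
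Since $D$ is continuous and strictly increasing, the lemma follows. ∎

**Lemma 4.3.** *For large $k$ there is a diffeomorphism $\Psi:X\to X'$ which equals $\iota$ near infinity and satisfies $\|\Psi^*g'-g\|_{C^2(X,g)}=o(1)$.*

*Proof.* Both fillings converge smoothly to $H$ about arbitrary base points. A distance preserving map from a ball of $H$ into $H$ is the restriction of an isometry. So by Lemma 4.2 and compactness, for each $p$ there is a linear isometry $J:T_pX\to T_{\Phi(p)}X'$ such that
$$\Psi_p=\exp_{\Phi(p)}\circ J\circ\exp_p^{-1}$$
is within $o(1)$ of $\Phi$ on $B(p,4)$. On this ball $\Psi_p^*g'-g=o(1)$ in $C^m$, for each fixed $m$. For $p$ near infinity we take $\Psi_p=\iota$ instead, which has the same properties by (4.1).

Two of these maps are $o(1)$-close in $C^0$ on their common domain, and have bounded derivatives in normal coordinates. By interpolation they are $o(1)$-close in $C^3$ on slightly smaller balls.

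Take a maximal $1$-separated set $\{p_i\}$ and a partition of unity $\chi_i$ subordinate to the balls $B(p_i,2)$, with uniformly bounded derivatives. Let $\Psi(z)$ be the center of mass [Ka] of the points $\Psi_{p_i}(z)$ with weights $\chi_i(z)$. The center of mass is a smooth function of the points and weights, with uniform bounds, and it equals the common value when the points coincide. So $\Psi$ is locally $o(1)$-close in $C^3$ to the maps $\Psi_{p_i}$, and it equals $\iota$ near infinity. This gives the estimate.

Since $\Psi^*g'$ is a complete metric, $\Psi$ is a covering map. It equals the injective map $\iota$ off a compact set $K$, so a point outside $\Psi(K)$ has only one preimage. Thus $\Psi$ is a diffeomorphism. ∎

Put $\hat g=\Psi^*g'$. By (4.1), $\hat g-g\in H^1(X,g)$. The last lemma uses the harmonic map gauge, as in [GL], and Koiso's Bochner formula [Ko]. What matters is that no smallness is required of the $H^1$ norm.

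**Lemma 4.4.** *For large $k$ there is a diffeomorphism $G$ of $X$, at bounded distance from the identity, with $G^*g=\hat g$.*

*Proof.* We first find a harmonic map $G=\exp V:(X,\hat g)\to(X,g)$. Transport its tension field back along the geodesics $t\mapsto\exp(tV)$. The Jacobi operator of the identity of $(X,g)$ is $\Delta+\operatorname{Ric}=\Delta-n$, so the result has the form
$$\tau_0+(\Delta-n)V+Q(V).$$
Here $\tau_0$ is the tension field of the identity map. It lies in $L^2$, and $\|\tau_0\|_{C^\alpha}=o(1)$.

On the ball of small radius $\beta$ in $C^{2,\alpha}$, the map $Q$ into $C^\alpha$ has Lipschitz constant at most $C(\beta+o(1))$. It also satisfies the pointwise bound
$$|Q(V)|\le C(\beta+o(1))\big(|V|+|\nabla V|+|\nabla^2V|\big).$$
The constants are uniform because $X$ has uniformly bounded geometry.

The operator $n-\Delta$ is an isomorphism $C^{2,\alpha}\to C^\alpha$, by the maximum principle and Schauder estimates. It is an isomorphism $H^2\to L^2$, by integration by parts and local estimates. Both inverses are uniformly bounded, and they agree on $C^\alpha\cap L^2$.

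So for a small fixed $\beta$, the iteration
$$V_0=0,\qquad V_{j+1}=(n-\Delta)^{-1}\big(\tau_0+Q(V_j)\big)$$
converges in $C^{2,\alpha}$ and stays bounded in $H^2$. The limit $V$ is smooth, lies in $H^2$, and has $\|V\|_{C^{2,\alpha}}=o(1)$. The map $G$ is then a covering map homotopic to the identity, and so a diffeomorphism.

Let $g_1=G^*g$ and $S=\hat g-g_1$. Then $S\in H^1$ and $\|S\|_{C^0}=o(1)$, and the identity $(X,\hat g)\to(X,g_1)$ is harmonic. From now on use the connection and norms of $g_1$. Let $\mathring R$ be the action of its curvature on symmetric tensors, normalized by $\mathring Rg_1=\operatorname{Ric}$. Since the curvature tends to $-1$,
$$\langle\mathring RS,S\rangle=|S|^2-(\operatorname{tr}S)^2+o(1)|S|^2\le(1+o(1))|S|^2.\tag{4.3}$$

Both metrics are Einstein with the same constant. DeTurck's formula for the Ricci tensor in this gauge [Sh, Lemma 2.1] therefore gives
$$\hat g^{ab}\nabla_a\nabla_bS+2\mathring RS=O\big(|S|^2+|\nabla S|^2\big).$$
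Pair this with $S$ and integrate by parts, which is permitted since $S\in H^1$ and $g_1$ is complete. We obtain
$$\int|\nabla S|^2\le2\int\langle\mathring RS,S\rangle+o(1)\int\big(|S|^2+|\nabla S|^2\big).\tag{4.4}$$

On the other hand, expanding $\int\frac12|\nabla_iS_{jl}-\nabla_jS_{il}|^2+|\operatorname{div}S|^2\ge0$ gives Koiso's inequality
$$\int|\nabla S|^2\ge n\int|S|^2+\int\langle\mathring RS,S\rangle.\tag{4.5}$$
By (4.3) and (4.4), $\int|\nabla S|^2\le3\int|S|^2$ for large $k$. Then (4.3), (4.4) and (4.5) give $(n-1-o(1))\int|S|^2\le0$. Hence $S=0$. ∎

*Proof of Theorem 0.1.* If the theorem fails, there is a sequence $M_k$ with $\lambda_k\to1$, each having two fillings for which the conclusion is false. For large $k$, Lemmas 4.3 and 4.4 give an isometry $\Psi\circ G^{-1}:X\to X'$. Near infinity it is at bounded distance from $\iota$. By (2.2) it extends continuously to the identity of $M$, a contradiction. ∎

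*Proof of Corollary 0.2.* It suffices to construct a hyperbolic filling, and we may assume $\lambda>2^{-2/n}$. Choose $h$ with $R_h>0$. By the Schoen–Yau theorem quoted in Section 2, $M=\Omega/\Gamma$, where $\Omega=S^n\setminus\Lambda$, $\dim\Lambda\le\frac{n-2}2$, and $\Gamma$ is a Möbius group. It acts properly discontinuously on $\Omega$, and hence on $H\cup\Omega$.

For $y\in H$, let $u_y$ be the density $P_y$ expressed in the lift of $h$ to $\Omega$. Then $\int_\Omega u_y^q\,dv=1$. The set $\Lambda$ has zero $H^1$ capacity, and the integrand of $E$ is nonnegative in this metric. Cutting off near $\Lambda$ and using Fatou's lemma, we get $E_\Omega(u_y)\le1$.

Let $m$ be the order of the stabilizer of $y$, and put
$$U=\Big(\sum_{y'\in\Gamma y}u_{y'}^q\Big)^{1/q}.$$
This function descends to $M$. Since $q\ge2$, we have $U^2\le\sum u_{y'}^2$ and $|\nabla U|^2\le\sum|\nabla u_{y'}|^2$. So $\|U\|_q^q=1/m$ and $E(U)\le1/m$, and (1.1) gives $\lambda\le m^{-2/n}$. Thus $m=1$, and $\Gamma$ acts freely on $H$.

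Finally, $R_h>0$ gives $\int_\Omega u_y^2\,dv\le C$, so $\sup u_y\ge c_0>0$ for all $y$. Let $K\subset\Omega$ be compact with $\Gamma K=\Omega$. Then every orbit in $H$ meets the set $\{y:\max_Ku_y\ge c_0\}$, whose closure in $H\cup S^n$ lies in $H\cup K$. Therefore $(H\cup\Omega)/\Gamma$ is compact, and $H/\Gamma$ is a filling. ∎

**Remark 4.5.** The constant $\epsilon(n)$ comes from a compactness argument and is not explicit. Outside the locally conformally flat case, Theorem 0.1 does not assert that a filling exists. We do not know whether the exponent $d_n$ in Theorem 0.3 is optimal.
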